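# A Russo–Seymour–Welsh theorem for all planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider site percolation with parameter at most $1/2$ on an arbitrary finite planar graph. We show that if two vertices are joined by $N$ disjoint open paths on average, then the graph contains order $N$ disjoint *deterministic* subgraphs, each of which joins them with probability at least $1/2$. The logarithm of the disconnection probability has the same order. The constants are absolute, and no symmetry or degree bound is assumed. The theorem fails for every parameter in $(1/2,1)$. As applications, we obtain crossing bounds in terms of effective conductance, and reduce Benjamini's square tiling conjecture to a qualitative statement. We also show that a properly drawn infinite planar graph which percolates at $p\le 1/2$ contains infinitely many disjoint subgraphs which percolate at $p$.

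## 1 Introduction

The crossing estimates of Russo [13] and of Seymour and Welsh [14] underlie most of what is known about critical percolation in the plane. They convert a crossing of a wide shape into a crossing of a long and thin one. The classical proofs glue together reflected and translated copies of a crossing event. The very general theorem of Köhler-Schindler and Tassion [9] dispenses with independence, but still uses the symmetries of the lattice.

Percolation on general planar graphs has recently become accessible by other means. Glazman, Harel and Zelesko [4] proved a conjecture of Benjamini and Schramm [2]: at $p\le1/2$ a planar graph has either no infinite cluster or infinitely many. Li [10], using an orthogonality identity from [11], bounded crossing probabilities at $p=1/2$ by a constant times an effective conductance. The first result is qualitative, and the second inequality is informative only when the conductance is small. Benjamini's conjecture [1] on crossings of square tilings asks for a bound on a shape which is not thin. Peled [12] proved a version of it for parameters far from $1/2$.

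This raises the problem of carrying out the Russo–Seymour–Welsh step on a graph with no symmetry at all. If a shape is crossed with overwhelming probability, must it contain a thin deterministic part which is still crossed with probability $1/2$? We answer this affirmatively for all planar graphs and all $p\le 1/2$, and determine the number of disjoint such parts up to a constant factor.

We do not prove Benjamini's conjecture for unbounded degrees. What we obtain in that direction is stated in Section 1.3.

### 1.1 The setup and the assumptions

A *network* is a finite simple planar graph $G=(V,E)$ with two distinct non-adjacent vertices $s,t$, the *terminals*. They need not lie on a common face. The network is *facial* if it remains planar when the edge $st$ is added.

Put $V^\circ=V\setminus\{s,t\}$. The vertices $v\in V^\circ$ are open independently with probabilities $p_v$, and closed otherwise. Except in Section 4 we assume
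$$0\le p_v\le \tfrac12\qquad\text{for all }v. \tag{1}$$

A *crossing* is a path in $V^\circ$ from a neighbour of $s$ to a neighbour of $t$; it may consist of one vertex. Open clusters are taken in $V^\circ$. For $U\subset V^\circ$, let $G[U]$ be the network induced on $U\cup\{s,t\}$.

**Definition 1.1.** A deterministic set $U\subset V^\circ$ is a *corridor* if it contains an open crossing with probability at least $1/2$.

We compare four quantities:

- $\Lambda=\log(1/q)$, where $q$ is the probability that there is no open crossing;
- $\mathbb E N$, where $N$ is the maximal number of vertex-disjoint open crossings;
- $\mathbb E K$, where $K$ is the number of open clusters containing a crossing;
- $M$, the maximal number of pairwise disjoint corridors.

**Remark 1.2.** If some crossing is disjoint from $U$, then $G[U]$ is facial, because that crossing can be contracted to an edge $st$.

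### 1.2 Main theorem

**Theorem 1.3.** *There is an absolute constant $C$ such that, for every network and all parameters satisfying (1), each of the numbers*
$$1+\Lambda,\qquad 1+\mathbb E N,\qquad 1+\mathbb E K,\qquad 1+M$$
*is at most $C$ times any other.*

The essential assertion is the lower bound on $M$. It says that disjoint regions carrying a fixed proportion of the maximal flow can be chosen before the configuration is seen. The constant $1/2$ in Definition 1.1 is immaterial, since a union of $j$ disjoint corridors is crossed with probability at least $1-2^{-j}$. By contrast, the constant $1/2$ in (1) cannot be increased; see Section 4.

The corridors come from the following result, which also applies to circuits in annuli and is not restricted to dimension two. Call a finite graph *simply connected* if it is the one-skeleton of a connected, simply connected simplicial complex. A *separator* of two vertex sets $X,Y$ is a set disjoint from $X\cup Y$ which meets every path from $X$ to $Y$. Let $T(X,Y)$ be the maximal number of disjoint open separators.

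**Theorem 1.4.** *Let the vertices of a simply connected graph be open independently with probabilities at most $1/2$, and let $X,Y$ be nonempty connected sets. Then there are $k\ge0$ pairwise disjoint deterministic sets, each containing an open separator of $X$ and $Y$ with probability at least $1/2$, where*
$$\mathbb E\,T(X,Y)\le 61k+60.$$

### 1.3 The principal application: crossing bounds

Let $\mathcal C(G)$ be the effective conductance between $s$ and $t$ with unit edge conductances. Li [10, Sections 1.5 and 3] proved that every facial network satisfies
$$\mathbb P_{1/2}(\text{there is an open crossing})\le 30\,\mathcal C(G). \tag{2}$$
Theorem 1.3 turns this into a bound which is nontrivial for every value of the conductance.

**Corollary 1.5.** *There is an absolute constant $C$ such that every network satisfies, under (1),*
$$q\ge e^{-C(1+\mathcal C(G))}\qquad\text{and}\qquad \mathbb E N\le C(1+\mathcal C(G)).$$

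Consider a tiling of the unit square by finitely many squares, at most three of which meet at any point, and colour the squares by independent fair coins. Benjamini [1, Conjecture 2.2] conjectured that the probability of a black left–right crossing is bounded below by an absolute constant.

Let $r_v$ be the side of the square $v$, and let $\bar d=\sum_v\deg(v)\,r_v^2$ be the mean degree weighted by area. Attach terminals to the bottom and top sides. The height of the centres is a test function of energy at most $(1+\bar d)/2$. If there is no white vertical crossing, then there is a black horizontal one. Corollary 1.5 therefore gives the lower bound $e^{-C'(1+\bar d)}$ for Benjamini's probability.

Without control of the degrees, the natural replacement for conductance is the vertex modulus
$$\operatorname{Mod}(G)=\min\Big\{\sum_{v\in V^\circ}m(v)^2:\ m\ge0,\ \sum_{v\in\gamma}m(v)\ge1\text{ for every crossing }\gamma\Big\}.$$
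The choice $m(v)=r_v$ shows that $\operatorname{Mod}(G)\le1$ for every tiling as above.

An infinite locally finite graph is *properly drawn* if it is embedded in the plane so that every compact set meets finitely many vertices and edges. Following He and Schramm [6], it is *VEL-parabolic* if some square-summable $m\ge0$ has infinite sum along every infinite simple path.

**Corollary 1.6.** *At $p=1/2$ the following statements are equivalent.*

1. *There is $\varepsilon>0$ such that every network with $\operatorname{Mod}(G)\le\varepsilon$ has $q\ge\varepsilon$.*
2. *There is $C$ such that every network has $q\ge e^{-C(1+\operatorname{Mod}(G))}$.*
3. *Every properly drawn VEL-parabolic graph almost surely has no infinite open cluster.*

*In particular, each of them implies Benjamini's conjecture for finite tilings.*

We leave open whether these three statements hold.

### 1.4 An application to infinite graphs

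The theorem of [4] produces infinitely many clusters, whose positions are random. For properly drawn graphs we can choose disjoint percolating regions in advance.

**Corollary 1.7.** *Suppose that percolation satisfying (1) on a properly drawn graph has an infinite open cluster with positive probability. Then the graph has infinitely many vertex-disjoint deterministic subgraphs, each of which almost surely contains an infinite open cluster.*

### 1.5 Structure of this paper

Section 2 describes separators by passage times and proves the lemma in which (1) is combined with simple connectivity. Section 3 proves the theorems and corollaries; its central step is Proposition 3.3. Section 4 shows that both planarity and (1) are needed. The elementary topological facts are collected in the appendix.

## 2 Separators and passage times

In this section $H$ is a simply connected graph whose vertices are open independently with probabilities at most $1/2$. Sets appearing as arguments of $T$ are nonempty.

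We use three standard facts about product measures.

- Decreasing events are positively correlated (Harris [5]).
- The probability that several increasing events occur on disjoint sets of vertices is at most the product of their probabilities (van den Berg and Kesten [3]).
- Under (1), the set of closed vertices stochastically dominates the set of open vertices.

### 2.1 Passage times

The two lemmas of this subsection are standard in critical first-passage percolation; compare [8]. We include proofs in the form that we need.

Let $\tau_X(z)$ be the least number of open interior vertices on a path from $X$ to $z$. The endpoints are not counted. For adjacent $z,z'$ we have
$$\tau_X(z')\le\tau_X(z)+\mathbf 1\{z\text{ is open},\ z\notin X\}. \tag{3}$$
Define the disjoint open sets
$$W_i=\{z\notin X:\ z\text{ is open},\ \tau_X(z)=i\},\qquad i\ge0.$$

**Lemma 2.1.** *We have $T(X,Y)=\min_{y\in Y}\tau_X(y)$, and $W_i$ is a separator of $X$ and $Y$ whenever $i<T(X,Y)$. For integers $j,k\ge1$,*
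$$\mathbb P(T(X,Y)\ge jk)\le\mathbb P(T(X,Y)\ge k)^j,\qquad \mathbb E\,T(X,Y)\le\frac{k}{\mathbb P(T(X,Y)<k)}. \tag{4}$$

*Proof.* Disjoint open separators contribute distinct open interior vertices to every path from $X$ to $Y$. Hence $T(X,Y)\le\min_Y\tau_X$.

Conversely, let $i<\min_Y\tau_X$, so that $W_i$ is disjoint from $X\cup Y$. On a path from $X$ to $Y$, take the first vertex with $\tau_X>i$. By (3), its predecessor belongs to $W_i$. Thus $W_i$ is a separator, and the first two claims follow.

On the event $\{T\ge jk\}$, the increasing event $\{T\ge k\}$ occurs on $j$ disjoint sets. This gives the first inequality in (4). The second follows from $\mathbb ET\le k\sum_{j\ge0}\mathbb P(T\ge jk)$. ∎

**Lemma 2.2.** *Let $X$ be connected, let $A,B$ be vertex sets, and put*
$$Z=\{z:\ \tau_X(z)\le T(X,A)\}.$$
*Then $Z$ is connected, contains $X$, meets $A$, and*
$$T(X,B)\le T(X,A)+1+T(Z,B). \tag{5}$$
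*For every possible value $Z_0$ of $Z$, the variable $T(Z_0,B)$ is independent of the event $\{Z=Z_0\}$.*

*Proof.* Write $k=T(X,A)$. Clearly $Z$ contains $X$ and meets $A$. An optimal path from $X$ to a vertex of $Z$ stays in $Z$, so $Z$ is connected.

To prove (5), take an optimal path from $Z$ to $B$ and precede it by an optimal path from $X$ to its starting vertex. The junction contributes at most one open vertex.

Now change the configuration outside $Z$. A path from $X$ which leaves $Z$ has more than $k$ open interior vertices before its first vertex outside $Z$, and these are unchanged. Paths within $Z$ are unaffected. Hence $\tau_X$ is unchanged on $Z$ and still exceeds $k$ outside it, so $k$ and $Z$ are unchanged. The event $\{Z=Z_0\}$ therefore depends only on the states in $Z_0$. The variable $T(Z_0,B)$ depends only on the states outside $Z_0$. ∎

### 2.2 A linking lemma

The next lemma says that if $J$ is reached before $P$, then any connected set leading to $P$ is likely to be joined to $J$ at no cost.

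**Lemma 2.3.** *Let $S,P,J,Z$ be deterministic connected sets. Suppose that $Z\supset S$, and that both $Z$ and $J$ meet $P$. Then*
$$\mathbb P\big(T(Z,J)=0\big)\ge\mathbb P\big(T(S,J)<T(S,P)\big).$$

*Proof.* Consider a configuration in which $k:=T(S,J)<T(S,P)$, and define $W_k$ with $X=S$. By Lemma 2.1 it separates $S$ from $P$. Let $W\subset W_k$ be a separator of $S$ and $P$ which is minimal under inclusion. It is open, and by Lemma A.2 it is connected.

The set $Z$ contains a path from $S$ to $P$, so it meets $W$.

The set $J$ also meets $W$. To see this, choose $y\in J$ with $\tau_S(y)=k$ and an optimal path from $S$ to $y$. Its open interior vertices have $\tau_S\le k-1$, so the path avoids $W$ except possibly at $y$. Continue it inside $J$ until it reaches $P$. The resulting walk must meet $W$, and it can do so only in $J$.

Thus $Z$ and $J$ are joined by an open path whenever $T(S,J)<T(S,P)$. By stochastic domination, a closed path between them is at least as likely as an open one. A closed path implies $T(Z,J)=0$. ∎

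## 3 Proof of the main theorem

### 3.1 Reformulation of the main theorem

Disjoint corridors are crossed independently, and distinct clusters are disjoint. Therefore
$$M\log2\le\Lambda,\qquad M\le2\,\mathbb EN,\qquad \mathbb EK\le\mathbb EN. \tag{6}$$
It remains to prove the following two propositions.

**Proposition 3.1.** *Under (1), $\ \Lambda\le(8\,\mathbb EK+3)\log8$ and $\mathbb EN\le7(8\,\mathbb EK+3)$.*

**Proposition 3.2.** *Under (1), $\ \mathbb EK\le61(M+1)$.*

By Lemma A.1, a network can be extended to a triangulation of the sphere in which it is an induced subgraph. We always give the added vertices the parameter $0$. This preserves (1) and changes none of the four quantities.

### 3.2 Counting crossing clusters

The idea of this subsection is to cut a boundary into arcs and alternate open and closed arms. It is due to Glazman, Harel and Zelesko [4].

*Proof of Proposition 3.1.* Assume that $G$ is a triangulation. For a set $I$ of neighbours of $s$, let $q(I)$ be the probability that no open crossing starts in $I$. Then $q(\{u\})\ge1/2$, and Harris' inequality gives $q(I\cup I')\ge q(I)q(I')$.

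Go through the neighbours of $s$ in cyclic order, ending the current arc as soon as its value of $q$ is at most $1/4$. This gives consecutive arcs $I_1,\dots,I_n$ with
$$\tfrac18\le q(I_j)\le\tfrac14,$$
and a possibly empty remainder $I_{n+1}$ with $q(I_{n+1})>1/4$. By Harris' inequality,
$$\Lambda\le(n+1)\log8. \tag{7}$$
By the van den Berg–Kesten inequality, the expected maximal number of disjoint open crossings starting in $I_j$ is at most $\sum_{k\ge1}(7/8)^k=7$. Hence
$$\mathbb EN\le7(n+1). \tag{8}$$

For $j\le n$, an open crossing starts in $I_j$ with probability at least $3/4$. By domination, the same holds for a closed crossing. For $1\le i\le(n-1)/2$, call $i$ *good* if an open crossing starts in $I_{2i}$ and closed crossings start in both $I_{2i-1}$ and $I_{2i+1}$. Each such $i$ is good with probability at least $1/4$.

The open crossings belonging to two good indices $i\ne i'$ lie in different clusters. Otherwise an open path between their starting vertices, together with $s$, would form a cycle. This cycle would separate the starting vertices of the closed crossings from $I_{2i-1}$ and $I_{2i+1}$. But those two crossings are joined through $t$ and avoid the cycle.

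It follows that $\mathbb EK\ge\frac14\lfloor(n-1)/2\rfloor\ge(n-2)/8$. Insert $n+1\le8\,\mathbb EK+3$ into (7) and (8). ∎

### 3.3 Construction of deterministic layers

We return to the simply connected graph $H$ of Section 2. We need a deterministic neighbourhood of a set $S$ which usually contains an open separator, and whose removal costs only a bounded amount of passage time.

**Proposition 3.3.** *Let $S,Y$ be connected sets with $\mathbb E\,T(S,Y)>60$. Then there is a connected set $S'\supset S$, disjoint from $Y$, such that*

1. *$S'\setminus S$ contains an open separator of $S$ and $Y$ with probability at least $1/2$;*
2. *$\mathbb E\,T(S,Y)\le\mathbb E\,T(S',Y)+61$.*

*Proof.* Call a connected set $P\supset Y$ *remote* if
$$\mathbb P(T(S,P)\ge15)\ge\tfrac34.$$
By (4),
$$\mathbb E\,T(S,P)\le60\quad\text{if $P\supset Y$ is connected and not remote.} \tag{9}$$
In particular $Y$ is remote.

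Let $R$ be the union of all remote sets. It is connected, contains $Y$, and is disjoint from $S$. Let $S'$ be the component of $H-R$ containing $S$.

*Proof of 2.* Apply Lemma 2.2 with $X=Y$, $A=S'$ and $B=S$. Every possible value of $Z$ is a connected set containing $Y$ and a vertex outside $R$, so it is not remote. By (9) and the independence in Lemma 2.2, $\mathbb E\,T(Z,S)\le60$. Taking expectations in (5) gives assertion 2.

*Proof of 1.* We claim that
$$\mathbb P(T(S,R)=0)\le\tfrac12. \tag{10}$$
A union bound over the remote sets is not available, since their number is uncontrolled. We compare all of them with one test set.

If $\mathbb P(T(S,R)\ge2)\ge3/4$, then (10) holds. Otherwise, grow $Y$ to $R$ through connected sets, adding one vertex at a time. Since $Y$ is remote, there are consecutive sets $J\subset J^+$ in this sequence with
$$\mathbb P(T(S,J)\ge2)\ge\tfrac34,\qquad \mathbb P(T(S,J^+)\ge2)<\tfrac34. \tag{11}$$
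The added vertex is adjacent to $J$, so $T(S,J)\le T(S,J^+)+1$ by (3). Thus $\mathbb P(T(S,J)\ge3)<3/4$, and (4) yields
$$\mathbb P(T(S,J)\ge15)\le(3/4)^5<\tfrac14.$$
Consequently every remote set $P$ satisfies
$$\mathbb P\big(T(S,J)<T(S,P)\big)\ge\tfrac12.$$

Let $Z_0\supset S$ be any deterministic connected set meeting $R$. It meets some remote set $P$. The set $J$ meets $P$ too, since both contain $Y$. Lemma 2.3 gives
$$\mathbb P(T(Z_0,J)=0)\ge\tfrac12. \tag{12}$$

Now apply Lemma 2.2 with $X=A=S$ and $B=J$, so that $Z=\{\tau_S=0\}$. This set meets $R$ exactly when $T(S,R)=0$. By (5), (12) and the independence in that lemma,
$$\mathbb P(T(S,J)\le1)\ge\mathbb P\big(Z\cap R\ne\emptyset,\ T(Z,J)=0\big)\ge\tfrac12\,\mathbb P(T(S,R)=0).$$
The left side is at most $1/4$ by (11). This proves (10).

Finally, suppose that $T(S,R)\ge1$. Stop any path from $S$ to $Y$ at its first visit to $R$, and keep the part beginning at its last preceding visit to $S$. The interior of this part lies in $S'\setminus S$ and contains an open vertex. Hence the open vertices of $S'\setminus S$ separate $S$ from $Y$. ∎

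*Proof of Theorem 1.4.* Put $S_0=X$. As long as $\mathbb E\,T(S_i,Y)>60$, let $S_{i+1}$ be the set given by Proposition 3.3. The sets increase strictly, so the process stops at some $S_k$.

The differences $S_{i+1}\setminus S_i$, for $0\le i<k$, are pairwise disjoint. Each contains an open separator of $S_i$ and $Y$, hence of $X$ and $Y$, with probability at least $1/2$. Summing assertion 2 gives $\mathbb E\,T(X,Y)\le61k+60$. ∎

### 3.4 From layers to corridors

**Lemma 3.4.** *Under (1), a facial network satisfies $\mathbb EN\le61M+60$.*

*Proof.* Add a vertex $o$ adjacent to $s$ and $t$ only. The graph remains planar. Extend it to a triangulation of the sphere by Lemma A.1, and remove the open star of $o$.

The result is a triangulated disc $D$ with $s$ and $t$ on its boundary. The rest of the boundary consists of two nonempty arcs $X,Y$ of added vertices, which are always closed.

Let $H$ be the subcomplex of $D$ spanned by the vertices other than $s,t$. Since $s$ and $t$ are not adjacent, radial projection in their stars shows that $H$ is a deformation retract of a disc with two boundary points removed. Thus $H$ is connected and simply connected.

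The sets $\{s\},X,\{t\},Y$ occur in this order on $\partial D$. Every path in $H$ from $X$ to $Y$ therefore meets every crossing. Open crossings are disjoint from $X\cup Y$, so $T(X,Y)\ge N$.

Conversely, let $W$ be an open separator of $X$ and $Y$ in $H$. Colour $W\cup\{s,t\}$ red and the other vertices blue. There is no blue path from $X$ to $Y$, so Lemma A.3 gives a red path from $s$ to $t$. Thus $W$ contains an open crossing, which uses only vertices and edges of $G$.

The sets supplied by Theorem 1.4, intersected with $V^\circ$, are therefore disjoint corridors. ∎

*Proof of Proposition 3.2.* We may assume that $\mathbb EK>1$. Examine the neighbours of $s$ in a fixed order. Whenever an open one is found, reveal its open cluster and the closed vertices adjacent to that cluster. Stop when a cluster containing a crossing is found, and let $Z$ be the set of revealed vertices.

Suppose that $K\ge1$. Then $Z$ contains a crossing, so $G[V^\circ\setminus Z]$ is facial by Remark 1.2. Every revealed vertex adjacent to an unrevealed one is closed. The crossing clusters of $G[V^\circ\setminus Z]$ are therefore exactly the other $K-1$ crossing clusters of $G$.

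Conditionally on the exploration, the unrevealed vertices retain their product law. Since $\mathbb E(K-1)^+\ge\mathbb EK-1$, there is a deterministic $Z_0$ such that $G[V^\circ\setminus Z_0]$ is facial and has at least $\mathbb EK-1$ crossing clusters on average. Its corridors are corridors of $G$. Lemma 3.4 gives $\mathbb EK-1\le61M+60$. ∎

### 3.5 Proof of the main theorem

By Proposition 3.1, both $1+\Lambda$ and $1+\mathbb EN$ are at most a constant times $1+\mathbb EK$. By Proposition 3.2, the latter is at most a constant times $1+M$. By (6), $1+M$ is at most twice each of $1+\Lambda$ and $1+\mathbb EN$. This proves Theorem 1.3. ∎

### 3.6 The proofs of the corollaries

If $U_1,\dots,U_k\subset V^\circ$ are disjoint, then
$$\mathcal C(G)\ge\sum_i\mathcal C(G[U_i]),\qquad \operatorname{Mod}(G)\ge\sum_i\operatorname{Mod}(G[U_i]). \tag{13}$$
Both inequalities follow by restricting an optimal test function to the subnetworks.

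*Proof of Corollary 1.5.* Suppose that $M\ge2$, and take $M$ disjoint corridors. Each induces a facial network by Remark 1.2, and remains a corridor when all parameters are raised to $1/2$. By (2), each has conductance at least $1/60$. Hence $M\le1+60\,\mathcal C(G)$ in all cases, and Theorem 1.3 applies. ∎

For the other two corollaries we approximate an infinite graph by networks. Let $\Gamma$ be connected and properly drawn, and let $B$ be a finite connected set. Choose finite sets $F_1\subset F_2\subset\cdots$ exhausting $\Gamma$ so that $F_1$ contains $B$ and its neighbours, and every component of $\Gamma-F_n$ is infinite.

These components are unbounded. The vertices of $F_n$ having a neighbour outside $F_n$ therefore lie on the outer face of the graph induced on $F_n$. Join them to a new vertex $t$, contract $B$ to a vertex $s$, and discard loops and repeated edges. This gives a network $G_n$. For $r\le n$, every crossing of $G_n$ begins with a crossing of $G_r$.

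If $\Gamma$ has an infinite open cluster with positive probability, it has one almost surely by Kolmogorov's zero–one law. An infinite cluster meeting $B$ gives an open crossing of every $G_n$. Hence, in this case,
$$\inf_n\Lambda(G_n)\ \text{ can be made arbitrarily large by the choice of }B. \tag{14}$$

*Proof of Corollary 1.7.* We may assume that the graph is connected. By (14) and Theorem 1.3, choose $B$ so that every $G_n$ has two disjoint corridors $U_n,U_n'$. Along a subsequence their indicator functions converge pointwise to those of two disjoint sets $U,U'$.

Fix $r$. For large $n$ in the subsequence, $U_n\cap F_r=U\cap F_r$. Hence $U$ contains an open crossing of $G_r$ with probability at least $1/2$. These events decrease in $r$. On their intersection, $U$ contains arbitrarily long open paths starting in a fixed finite set, and so contains an infinite open cluster.

By the zero–one law, $U$ contains an infinite open cluster almost surely. The same holds for $U'$. Keep $U$, repeat the argument in the graph induced on $U'$, and continue. ∎

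*Proof of Corollary 1.6.* **1 ⇒ 2.** Choose $j$ with $2^{-j}<\varepsilon$. A union of $j$ disjoint corridors induces a network with $q<\varepsilon$, whose modulus must then exceed $\varepsilon$. By (13),
$$M\le j\big(1+\operatorname{Mod}(G)/\varepsilon\big).$$
Apply Theorem 1.3.

**2 ⇒ 3.** Let $\Gamma$ be connected and properly drawn, and let $m$ witness its VEL-parabolicity. For any $B$, the least $m$-length of a crossing of $G_n$ tends to infinity. Otherwise local finiteness would give an infinite simple path of finite $m$-length.

Hence $\operatorname{Mod}(G_n)\to0$, and statement 2 gives $\inf_n\Lambda(G_n)\le C$ for every $B$. By (14), there is almost surely no infinite open cluster.

**3 ⇒ 1.** Suppose that statement 1 fails. For every $\varepsilon>0$ there is then a network with modulus at most $\varepsilon$ and $q<\varepsilon$. For small $\varepsilon$ it has five disjoint corridors, by Theorem 1.3. The union of four of them induces a facial network $G^\varepsilon$, of modulus at most $\varepsilon$, which is crossed with probability at least $15/16$.

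Take small numbers $\varepsilon_n$ with $\sum_n3^n\varepsilon_n<\infty$. In the rooted tree in which every vertex has three children, replace each edge between levels $n-1$ and $n$ by a copy of $G^{\varepsilon_n}$. Since these networks are facial, the resulting graph can be properly drawn.

The optimal weights on the copies form a square-summable function. Every infinite simple path crosses infinitely many copies, so the graph is VEL-parabolic. On the other hand, its open clusters dominate a branching process of mean $3\cdot\frac12\cdot\frac{15}{16}>1$. Thus statement 3 fails. ∎

## 4 The assumptions cannot be relaxed

### 4.1 Theorem 1.3 fails for $p>1/2$

**Proposition 4.1.** *For every $p\in(1/2,1)$ there is a sequence of facial networks, with $p_v=p$ for all $v$, along which $\Lambda\to\infty$ while $M$ stays bounded.*

*Proof.* The closed vertices on the triangular lattice are subcritical. By [7], there is $c=c(p)>0$ such that a given vertex is joined by a closed path to distance $n$ with probability at most $e^{-2cn}$.

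Take a parallelogram with $w$ rows and $L=\lfloor e^{cw}\rfloor$ columns, and attach the terminals to the first and last columns. If there is no open crossing, a closed path joins the bottom and top rows. Therefore
$$q\le Le^{-2c(w-1)}\longrightarrow0\qquad\text{as }w\to\infty.$$

Fix an integer $m$ with $(1-p)^{2/m}\ge e^{-c/2}$. Among any $m$ disjoint sets, one set $U$ has at most $wL/m$ vertices. At least half of the columns contain at most $2w/m$ vertices of $U$. In each such column, independently, all vertices of $U$ are closed with probability at least $e^{-cw/2}$. Thus $U$ is crossed with probability at most
$$\exp\big(-\tfrac12Le^{-cw/2}\big)\longrightarrow0.$$
It follows that $M<m$ for large $w$. ∎

### 4.2 Theorem 1.3 fails without planarity

Take $L=\lfloor2^{w/2}\rfloor$ columns of $w$ vertices, join consecutive columns completely, attach the terminals as before, and let $p=1/2$. Then $q\le L2^{-w}\to0$. The preceding count with $m=8$ shows that one of any eight disjoint sets is crossed with probability at most $\exp(-\frac12L2^{-w/4})\to0$. Hence $M<8$ for large $w$.

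## Appendix. Some topological facts

**Lemma A.1.** *Every finite simple planar graph is an induced subgraph of a simplicial triangulation of the sphere.*

*Proof.* Add isolated vertices if there are fewer than four, and then add edges until the graph is maximal planar. This is a simplicial triangulation of the sphere. Subdivide each added edge in turn, joining the new vertex to the opposite vertices of the two adjacent triangles. The triangulation remains simplicial, and no added edge between original vertices survives. ∎

The next lemma is a standard form of boundary connectivity. The parity argument follows Timár [15].

**Lemma A.2.** *In a simply connected graph $H$, every inclusion-minimal separator $W$ of two connected sets $X,Y$ is connected.*

*Proof.* Let $\Omega_X,\Omega_Y$ be the components of $H-W$ containing $X,Y$. By minimality, every vertex of $W$ has a neighbour in each of them.

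Suppose that $W$ splits into nonempty sets $W',W''$ with no edge between them. Mark the edges between $\Omega_X$ and $W'$. If a triangle contains a marked edge, its third vertex lies in $\Omega_X\cup W'$, so it contains exactly two marked edges. By simple connectivity, every cycle is a sum of triangles modulo two. Every cycle therefore contains an even number of marked edges.

However, a vertex of $W'$ can be joined to a vertex of $W''$ once through $\Omega_X$ and once through $\Omega_Y$. The resulting cycle contains exactly one marked edge, a contradiction. ∎

**Lemma A.3 (Hex lemma).** *Colour the vertices of a triangulated disc red and blue so that its boundary consists of four arcs of alternating colours. Then a red path joins the red arcs, or a blue path joins the blue arcs.*

*Proof.* Every triangle has zero or two bichromatic edges, and the boundary has four. Follow the chain of triangles entered through one bichromatic boundary edge until it exits through another. The red endpoints of the traversed edges form a red walk, and the blue endpoints form a blue walk. The entry and exit edges differ in at least one of their two boundary arcs. The walk of that colour is the required connection. ∎

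## References

[1] I. Benjamini, *Percolation and coarse conformal uniformization*, arXiv:1510.05196.

[2] I. Benjamini and O. Schramm, *Percolation beyond $\mathbb Z^d$, many questions and a few answers*, Electron. Comm. Probab. 1 (1996), 71–82.

[3] J. van den Berg and H. Kesten, *Inequalities with applications to percolation and reliability*, J. Appl. Probab. 22 (1985), 556–569.

[4] A. Glazman, M. Harel and N. Zelesko, *Planar percolation and the loop $O(n)$ model*, preprint, 2025.

[5] T. E. Harris, *A lower bound for the critical probability in a certain percolation process*, Proc. Cambridge Philos. Soc. 56 (1960), 13–20.

[6] Z.-X. He and O. Schramm, *Hyperbolic and parabolic packings*, Discrete Comput. Geom. 14 (1995), 123–149.

[7] H. Kesten, *Percolation Theory for Mathematicians*, Birkhäuser, 1982.

[8] H. Kesten and Y. Zhang, *A central limit theorem for "critical" first-passage percolation in two dimensions*, Probab. Theory Related Fields 107 (1997), 137–160.

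[9] L. Köhler-Schindler and V. Tassion, *Crossing probabilities for planar percolation*, Duke Math. J. 172 (2023), 809–838.

[10] Z. Li, *Site percolation, random walk and isoperimetric dimension on planar triangulations*, arXiv:2612.22187.

[11] OpenAI, *Cardy's formula for critical Poisson–Voronoi percolation*, preprint, September 2026, github.com/openai/math.

[12] R. Peled, *On the site percolation threshold of circle packings and planar graphs*, arXiv:2001.10855.

[13] L. Russo, *A note on percolation*, Z. Wahrsch. Verw. Gebiete 43 (1978), 39–48.

[14] P. D. Seymour and D. J. A. Welsh, *Percolation probabilities on the square lattice*, Ann. Discrete Math. 3 (1978), 227–245.

[15] Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013), 475–480.
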